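\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Arbitrary constants in anisotropic bootstrap percolation]{Arbitrary constants and corrections for bootstrap percolation of anisotropic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every two-dimensional bootstrap percolation model in the universality class of the anisotropic model, the critical probability on the torus of side $L$ is of order $(\log\log L)^2/\log L$. We show that the ratio of these two quantities can be made to follow any slowly varying, efficiently computable function with values in a suitable interval. It follows that the sharp threshold constants occurring in this class are exactly the positive limit computable real numbers. In particular, the constant can be uncomputable. It can also fail to exist, and its existence is undecidable. Finally, there is a model with the same constant $1/12$ as the anisotropic model for which the convergence has no computable rate.
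\end{abstract}

\maketitle

{\small\noindent
{\it MSC 2020.} 60K35, 82C43, 68Q80, 03D35.

\noindent
{\it Key words and phrases.} Bootstrap percolation, sharp threshold, finite-size effects, universality, computability.}

\section{Introduction}

\subsection{Motivation and statement of the main result}

An \emph{update family} $\U$ is a finite collection of finite subsets of $\ZZ^2\setminus\{0\}$, called \emph{rules}. In $\U$-bootstrap percolation, infected sites stay infected, and a site $z$ becomes infected once $z+X$ is infected for some $X\in\U$. We write $[A]$ for the set eventually infected from the initial set $A$. Let $A$ contain each site of the torus $\ZZ_L^2$ independently with probability $p$. We say that $A$ \emph{percolates} if $[A]=\ZZ_L^2$, and we write $p_c(\ZZ_L^2,\U)$ for the value of $p$ at which this has probability $1/2$.

In the \emph{anisotropic model} of Gravner and Griffeath \cite{GG}, the rules are the three-element subsets of $\{(\pm1,0),(\pm2,0),(0,\pm1)\}$. Van Enter and Hulshof \cite{vEH} found the order of its critical probability, and Duminil-Copin and van Enter \cite{DE} found the leading constant. Duminil-Copin, van Enter and Hulshof \cite{DEH} then obtained two further terms. Their result, stated for the square $[L]^2$, implies that
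\begin{equation}\label{e:aniso}
p_c\cdot\frac{\log L}{(\log\log L)^2}=\frac1{12}-\frac{\log\log\log L+O(1)}{3\log\log L}.
\end{equation}
They regard this model as the prototype of a whole universality class. This paper determines how much of \eqref{e:aniso} is shared by that class.

A unit vector $u$ is \emph{stable} if the half-plane $\Hb_u=\{z\in\ZZ^2:\langle z,u\rangle<0\}$ satisfies $[\Hb_u]=\Hb_u$. The \emph{difficulty} $\alpha(u)$ of an isolated stable direction is the least size of a set $Z$ for which $[\Hb_u\cup Z]\setminus\Hb_u$ is infinite. We say that $\U$ is \emph{of anisotropic type} if its stable directions are exactly $\pm e_1$ and $\pm e_2$, with
\[
\alpha(\pm e_1)=1\qquad\text{and}\qquad\alpha(\pm e_2)\ge2 .
\]
By the universality theorem of Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS}, for every such family the function
\[
\Lambda_\U(L):=p_c(\ZZ_L^2,\U)\cdot\frac{\log L}{(\log\log L)^2}
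\]
is bounded away from $0$ and $\infty$. Its limit, if there is one, is the \emph{sharp constant} of $\U$.

Put $j(x):=\lfloor\log_2\log_2x\rfloor$. We call a sequence of rationals $(\lambda_j)_{j\ge1}$ \emph{admissible} if $\lambda_j$ can be computed from $j$ in $2^{O(j)}$ steps and $|\lambda_{j+1}-\lambda_j|=O(1/j)$. Our main result is that every admissible sequence with values in a suitable interval occurs.

\begin{thm}\label{t:main}
Every positive real number lies in an open interval $I$ with the following property. For every admissible sequence $(\lambda_j)$ in $I$ there is an update family $\U$ of anisotropic type such that, as $L\to\infty$,
\[
p_c(\ZZ_L^2,\U)=\Big(\lambda_J+O\Big(\frac1J\Big)\Big)\frac{(\log\log L)^2}{\log L},\qquad J=j(\log L).
\]
For fixed $I$, the family $\U$ can be computed from a program for the sequence.
\end{thm}

A real number is \emph{limit computable} if it is the limit of a computable sequence of rationals. All computable reals have this property, and so do many uncomputable ones, such as the number whose binary digits encode the halting problem.

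\begin{cor}\label{c:main}
For update families of anisotropic type the following hold.
\begin{enumerate}[\upshape(a)]
\item A real number is the sharp constant of some family if and only if it is positive and limit computable.
\item Some families have no sharp constant, and no algorithm decides whether a given family has one.
\item There is a family with sharp constant $1/12$ for which no computable non-increasing function $f(L)\to0$ satisfies $|\Lambda_\U(L)-1/12|\le f(L)$ for all large $L$.
\end{enumerate}
\end{cor}

\subsection{The bootstrap percolation paradox}

Holroyd \cite{Hol} proved the first sharp threshold in bootstrap percolation, for the two-neighbour model, and his constant was far from the value suggested by simulations. The discrepancy is caused by slowly decaying corrections, which are now well understood for that model \cite{HMo,HT}. In \eqref{e:aniso} the correction decays much more slowly still.

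Theorem~\ref{t:main} shows that there is no limit to this effect, even within one universality class and for a fixed value of the constant. For example, the sequences $\lambda_j=\frac1{12}\pm\varepsilon/\lceil\sqrt j\,\rceil$, with $\varepsilon$ a small rational, give corrections of either sign and of order $(\log\log\log L)^{-1/2}$. For the family in Corollary~\ref{c:main}(c), no algorithm can say how large a lattice is needed to see the constant to a given accuracy.

\subsection{Universality and computability}

General update families were introduced by Bollob\'as, Smith and Uzzell \cite{BSU}, who divided them into supercritical, critical and subcritical ones. For every critical family, $p_c$ is determined up to a constant factor in \cite{BDMS}. The answer depends only on an integer $\alpha$ and on whether the family is \emph{balanced} or \emph{unbalanced}. Families of anisotropic type are unbalanced, with $\alpha=1$.

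Sharp constants are known for the Duarte model \cite{Duarte}, which is also unbalanced, and for a class of symmetric balanced threshold rules \cite{DH}. The extension of such results to general families is singled out in \cite{BDMS} as an important problem, and the natural conjecture is that every critical family has a sharp constant. Corollary~\ref{c:main} disproves this conjecture. It also rules out a general procedure for finding the constant when it does exist.

The closest earlier work is that of Balister, Bollob\'as, Morris and Smith \cite{BBMSu}; see also the introduction of \cite{BBMS}. They embed computations in bootstrap percolation to show that \emph{exponents} can be uncomputable, for supercritical families and for critical families in higher dimensions. We borrow from them the idea of running a Turing machine inside the dynamics. For critical families in the plane the exponent \emph{is} computable, by a theorem of Hartarsky and Mezei \cite{HMe}. A computation can therefore only affect the constant, and to detect it one needs matching sharp bounds.

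Our families are built for the purpose, and they are not threshold rules. We make no claim about threshold rules or about balanced families.

\subsection{The cost of a critical droplet}\label{s:cost}

Theorem~\ref{t:main} follows from an estimate of the size at which the torus starts to percolate. For integers $\beta$ and $m$, let
\begin{equation}\label{e:lambda}
\lambda(s):=\frac1m\Big(\frac{(\beta-1)^2}2+(\beta-2)(5-s)\Big).
\end{equation}

\begin{thm}\label{t:key}
There is an absolute constant $\beta_0$ with the following property. Given integers $\beta\ge\beta_0$ and $m\ge1$, and a program for an admissible sequence $(s_j)$ in $[\frac13,\frac12]$, one can compute an update family of anisotropic type for which the following holds with some $C>0$. Let $p\to0$ with $\frac1p\le\log L\le\frac1p\log^3\frac1p$, and put
\[
s:=s_{j(1/p)},\qquad\delta:=\frac1{2j(1/p)}.
\]
\begin{enumerate}[\upshape(a)]
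\item If $\log L\ge(\lambda(s)+C\delta)\frac1p\log^2\frac1p$, then with high probability $A$ percolates.
\item If $\log L\le(\lambda(s)-C\delta)\frac1p\log^2\frac1p$, then with high probability $A$ does not percolate.
\end{enumerate}
\end{thm}

Here is the reason for \eqref{e:lambda}. Throughout the paper we write
\[
h:=\frac1{mp}\log\frac1p,\qquad d:=5-s.
\]
The droplets of our model are sparse. They consist of pairs of infected rows, and a machine runs in the space between the two rows of each pair. As in \cite{DE,DEH}, the width of a droplet is exponential in its height: with $yh$ pairs of rows it spreads to width $p^{-x}$, where $x=1+y$.

Each of the two rows of a new pair needs $\beta$ consecutive initially infected sites above a \emph{permit}. Permits issued by the machine have density about $p^d$. In addition, about $p^{-2}$ permits per row can be forged at negligible cost. The number of permits in a row is therefore about $p^{-g_0(x)}$, where for $u\ge0$ we define
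\[
g_u(x):=\max\big\{\min\{x,2+u\},\,x-d\big\}.
\]
For $u\le\beta-2$ one has
\begin{equation}\label{e:integral}
2\int_1^\infty\big(\beta-g_u(x)\big)_+\,dx=(\beta-1)^2+2d(\beta-2-u).
\end{equation}
For $u=0$ this equals $2m\lambda(s)$. So a critical droplet should have probability about $p^{2m\lambda(s)h}$, and equating this with $L^{-2}$ gives the threshold in Theorem~\ref{t:key}.

\subsection{About the proofs}

Part (a) is a direct construction. The difficulty in part (b) comes from monotonicity and translation invariance. Droplets can occur at any vertical offset, and where two of them overlap, the rows of one are read by the other as part of its computation. We must show that this interference never pays, to leading order.

Three ingredients achieve this. First, each pair of rows encloses its own workspace, so the outermost row of any superposition gets no help. We use this to stop an arbitrary superposition at the same rate as a single droplet (Section~\ref{s:width}). Second, a perimeter inequality counts the rows that must be paid for with initially infected sites (Section~\ref{s:rows}). Third, interference over a long range requires a tall second droplet, whose rows cost more than the forged permits save (Section~\ref{s:upper}). We pass between scales by the argument of Aizenman and Lebowitz \cite{AL}.

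\subsection{Notation and definitions}

Elements of $A$ are called \emph{seeds}. We extend $A$ periodically and work in $\ZZ^2$. Intervals are sets of integers, and rows and columns are identified with their coordinates. The \emph{width} and \emph{height} of a set are the numbers of columns and rows of the smallest rectangle containing it. The constants $c$ and $C$, and those in $O(\cdot)$, may depend on the update family but not on $p$.

Note that $\delta\to0$, while $p^{-\delta}$ exceeds every power of $\log\frac1p$. Hence an event that fails with probability $\exp(-cp^{-1-\delta})$ holds, with high probability, at all $L^2$ translates simultaneously. We use Harris's inequality \cite{Har}, that increasing events are positively correlated. We also use that a binomial variable with mean $\mu$ exceeds $t\ge e^2\mu$ with probability at most $e^{-t}$.

\subsection{The structure of this paper}

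The update families are defined in Section~\ref{s:rules}, and Theorem~\ref{t:key}(a) is proved in Section~\ref{s:lower}. Sections~\ref{s:width} and~\ref{s:rows} contain the lemmas on horizontal and vertical growth, which are combined in Section~\ref{s:upper} to prove Theorem~\ref{t:key}(b). Theorem~\ref{t:main} and Corollary~\ref{c:main} are deduced in Section~\ref{s:pc}.

\section{The update families}\label{s:rules}

\subsection{The machine}

Fix, once and for all, a Turing machine with one tape, infinite to the right, that behaves as follows when its input is a program for $(s_j)$. It works in rounds $k=4,5,\dots$. In round $k$ it computes $s_{j(k)}$ and then counts down in binary from $2^b$, where $b=\lfloor(1/s_{j(k)}-1)\lfloor\log_2k\rfloor\rfloor$. It ends the round by spending one step on its first cell in a special state. Let $S$ be the set of times at which this happens.

Round $k$ lasts $k^{1/s_{j(k)}-1}(\log k)^{O(1)}$ steps. The rounds before $\sqrt k$ take at most $k^{3/2+o(1)}$ steps in total, and for $\sqrt k\le k'\le k$ we have $s_{j(k')}=s_{j(k)}+O(1/j(k))$. So round $k$ ends at time $k^{1/s_{j(k)}+O(1/j(k))}$. It follows that
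\begin{equation}\label{e:S}
|S\cap[1,n]|=p^{-s+O(\delta)}\qquad\text{uniformly for }\ \tfrac1p\le n\le\tfrac1p\log^2\tfrac1p.
\end{equation}

We record the configuration at time $n\ge1$ as a word $\omega_n(-1),\dots,\omega_n(\ell+n)$ over a finite alphabet $\Sigma$. Here $\ell$ is larger than the length of the input, the first and last letters are end markers $\vdash$ and $\dashv$, and each other letter describes a tape cell, with the state of the head if it is there. There is a function $f\colon\Sigma^3\to\Sigma$ such that
\[
\omega_{n+1}(i)=f\big(\omega_n(i-1),\omega_n(i),\omega_n(i+1)\big)\qquad\text{for }0\le i<\ell+n.
\]
We may assume that one letter $\oplus$ has the property that $\omega_n(i)=\oplus$ if and only if $i=0$ and $n\in S$.

The \emph{symbols} are the letters of $\Sigma$, a \emph{launch} symbol $\lozenge$, and a \emph{wildcard} $*$. An \emph{instruction} has input symbols at given horizontal offsets, and one resulting symbol. The instructions are:
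\begin{itemize}
\item letters $\sigma_{-1},\sigma_0,\sigma_1$ at offsets $-1,0,1$, with $\sigma_0$ not a marker, give $f(\sigma_{-1},\sigma_0,\sigma_1)$;
\item $\vdash$ at offset $0$ gives $\vdash$;
\item $\dashv$ at offset $0$ gives a blank cell, and $\dashv$ at offset $-1$ gives $\dashv$;
\item $\lozenge$ at offset $-i$ gives $\omega_1(i)$, for $-1\le i\le\ell+1$;
\item $*$ at offset $-1$ or $0$ gives $*$.
\end{itemize}
Starting from a single $\lozenge$ at position $0$, the symbols that can be derived in $n$ steps are exactly $\omega_n(i)$ at position $i$, for $-1\le i\le\ell+n$.

\subsection{The rules}

Choose an integer $w$ and disjoint sets $D_\sigma\subset\{1,\dots,w-1\}$, one for each symbol $\sigma$, with $|D_\lozenge|=5$ and $|D_\sigma|=10$ for all other $\sigma$. The set of symbols does not depend on the program, so $w$ is an absolute constant. Put
\[
Q:=6w^2,\qquad\beta_0:=500Qw,\qquad B:=3\beta.
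\]
A set of sites \emph{displays} $\sigma$ at the site $a$ if it contains $a+(\{0\}\times D_\sigma)$. A \emph{bar} is a set of $B$ consecutive sites in a row. A \emph{frame at $a$} is the union of a bar containing $a$ and its translate by $(0,w)$.

Every rule refers to a site $a$, its \emph{anchor}, and \emph{requires an infected frame at $a$}. Below, $b$ stands for either $a$ or $a+(0,w)$.

\begin{enumerate}
\item[(H)] Let $\epsilon,\epsilon'\in\{-1,1\}$ and $z=b+(\epsilon,\epsilon'Q)$. Suppose that the $B$ sites $z-(i\epsilon,0)$ with $1\le i\le B$ are infected, and that some site $b+(i\epsilon,0)$ with $1\le i\le m$ is infected. Then $z$ becomes infected. We call the site $b+(i\epsilon,0)$ the \emph{trigger}.

\item[(V)] Suppose that $a$ is the left end of its bar in the frame, that $\oplus$ or $*$ is displayed at $a$, and that the sites $b+(i,Q)$ with $0\le i<\beta$ are infected. Then each site $b+(i,Q)$ with $\beta\le i<B$ becomes infected. We call the symbol at $a$ the \emph{permit}, and the $\beta$ infected sites the \emph{key}.

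\item[(C)] Suppose that some instruction with result $\sigma$ has each of its inputs displayed at $a+(i,-Q)$, where $i$ is the offset of that input. Then each site of $a+(\{0\}\times D_\sigma)$ becomes infected.
\end{enumerate}

Listing all the choices involved gives a finite update family $\U$. Fix a constant $\nu\ge B+m$ such that every site used by a rule is within $\nu$ columns of the site being infected. It is also within $2Q$ rows of that site.

\begin{lemma}
The family $\U$ is of anisotropic type.
\end{lemma}

\begin{proof}
Apply (H) with $i=1$ and with a frame that ends at $a$ and extends in direction $-\epsilon e_1$. Relative to $z$, this rule lies in $\Hb_u$ for every $u$ in the open quadrant containing $(\epsilon,\epsilon')$. So all directions other than $\pm e_1$ and $\pm e_2$ are unstable.

Rules (V) and (C) use a site in the column of the site being infected. Rule (H) uses a site weakly to its left and a site weakly to its right. So $\pm e_1$ are stable. If one site is added next to $\Hb_{\pm e_1}$, then (H) infects all its translates by multiples of $(0,Q)$, so $\alpha(\pm e_1)=1$.

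Every rule uses at least two sites weakly above the site being infected, and at least two weakly below it. So $\pm e_2$ are stable, and adding one site to $\Hb_{\pm e_2}$ causes no further infection.
\end{proof}

\section{Growing a droplet: proof of Theorem \ref{t:key}(a)}\label{s:lower}

For $X\ge B$ and $k\ge2$ let
\[
R(X,k):=[0,X)\times\{iQ,\ iQ+w:0\le i<k\}.
\]
If $R(X,k)$ is infected, it can grow in two ways.

\emph{Horizontal step.} Suppose that for both $r\in\{0,w\}$ the set $[X,X+m)\times\{iQ+r:0\le i<k\}$ contains a seed. By (H), such a seed infects a site of column $X$. That site is then a trigger for its translates by $(0,\pm Q)$, and so on. Hence $R(X+1,k)$ is infected.

\emph{Vertical step.} Suppose that for both $r\in\{0,w\}$ there is an $x\in[0,X-B]$ such that a permit is eventually displayed at $(x,(k-1)Q)$ and $[x,x+\beta)\times\{kQ+r\}$ consists of seeds. Then (V) infects a bar in row $kQ+r$. Rule (H) extends this bar in both directions, with triggers taken from the row $Q$ below. Hence $R(X,k+1)$ is infected.

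\medskip
Let $k_0=\lceil\delta h\rceil$, $k_1=\lceil(\beta+10)h\rceil$ and $X_k=\lceil p^{-1-k/h}\rceil$. We bound from below the probability that $R(X_{k_1},k_1)$ is infected, using increasing events only.

\emph{Stage 1.} Require that $R(B,k_0)\subset A$, and that $A$ displays $*$ at $(i\lfloor1/p\rfloor,0)$ for $0\le i\le1/p$. This has probability at least $p^{O(\delta h)}$.

\emph{Stage 2.} For each $k\in[k_0,k_1]$, require the horizontal steps that take $R(X_{k-1},k)$ to $R(X_k,k)$, where for $k=k_0$ we start from width $B$. Since $(1-p)^{mk}\le p^{k/h}$, each step succeeds with probability at least $\exp(-Cp^{k/h})$. There are $O(p^{-k/h})$ steps for each $k>k_0$, and $O(p^{-1-k_0/h})$ for $k=k_0$. The product of these probabilities is $e^{-O(h)}$.

For each $k\in[k_0,k_1)$, also require the vertical step from $R(X_k,k)$ to $R(X_k,k+1)$. There are two sources of permits.
\begin{itemize}
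\item Since $k-1\ge1/p$, the wildcards of Stage 1 spread by (C) to $(x,(k-1)Q)$ for all $0\le x\le\frac12\min\{X_k,p^{-2}\}$.
\item Let $X_k/3\le x\le X_k/2$. If $A$ displays $\lozenge$ at $(x,(k-1-n)Q)$ for some $n\in S\cap[1,k-1]$, then the resulting computation fits inside the droplet and displays $\oplus$ at $(x,(k-1)Q)$. By \eqref{e:S}, this happens with probability $p^{d+O(\delta)}$ for each $x$.
\end{itemize}
Positions $x$ spaced $\beta$ apart give independent trials. Using the better of the two sources, a given new row receives a key above a permit with probability at least
\[
p^{(\beta-g_0(1+k/h))_++O(\delta)}.
\]
By Harris's inequality and \eqref{e:integral}, all the events of Stages 1 and 2 hold together with probability at least
\[
p^{(2m\lambda(s)+O(\delta))h}=\exp\Big(-\big(2\lambda(s)+O(\delta)\big)\frac1p\log^2\frac1p\Big).
\]
They depend on a rectangle of area $p^{-O(1)}$. So if $C$ in Theorem~\ref{t:key} is large, then with high probability a translate of $R(X_{k_1},k_1)$ is infected at each vertical offset modulo $Q$.

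\emph{Stage 3.} We have $X_{k_1}\ge p^{-\beta-11}$. So the seeds needed for a vertical step at this width, using a launch with $n=\min S$, are present except with probability $\exp(-cp^{-6})$. The seeds needed for a horizontal step with $k\ge p^{-3}$ are present except with probability $2\exp(-p^{-2})$. With high probability, both kinds of seeds are present at all translates. Each of our droplets then grows upwards for ever, and afterwards to the right for ever. Together they infect a quadrant, so by periodicity $A$ percolates. \qed

\section{An upper bound on horizontal growth}\label{s:width}

Infect the sites of $[A]\setminus A$ one at a time, in some legal order. We call these sites \emph{outputs}, and for each of them we record the rule, the anchor and the sites used. The \emph{class} of a row is its residue modulo $Q$, and the \emph{phase} of an output is the class of the row of its anchor. An output of phase $\phi$ lies in one of the rows
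\[
\B_\phi:=\phi+[0,w]+Q\ZZ.
\]
A frame of any other phase has a bar outside these rows. A bar consisting of seeds is called a \emph{birth}.

Two outputs are \emph{adjacent} if they are within $\nu$ columns and $2Q$ rows of each other. A \emph{cluster} is a connected component of the set of outputs present at some time. A \emph{$\phi$-free cluster} is defined in the same way from the outputs of phase other than $\phi$. We use two facts repeatedly.
\begin{itemize}
\item A site used by an output of a cluster is a seed or an earlier output of that cluster. For a $\phi$-free cluster, the same holds for sites outside the rows $\B_\phi$.
\item Every cluster arises by joining one new output to a bounded number of earlier clusters. The same holds for $\phi$-free clusters.
\end{itemize}
In particular, the first output of a $\phi$-free cluster uses a birth.

The \emph{anchor rows} of a cluster $\K$ are the rows of the anchors of its outputs. Let $N_\phi$ be the number of anchor rows of class $\phi$, and let $N=\sum_\phi N_\phi$. The \emph{size} of $\K$ is
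\[
\kappa(\K):=\max\Big\{\max_\phi N_\phi,\ \frac N{3w}\Big\}.
\]
The height of $\K$ is $O(\kappa(\K))$. Put
\[
k^*:=(\beta+4)h,\qquad W(k):=p^{-1-\delta-k/h},\qquad H:=\lceil C_0h\rceil.
\]
Here $C_0$ is a constant so large that $H$ rows contain any cluster formed by joining an output to clusters of size at most $k^*$, together with all the sites it uses. We also take $H\ge k^*+4Q$.

\begin{lemma}\label{l:width}
With high probability the following hold for all $k\le k^*$.
\begin{enumerate}[\upshape(a)]
\item Every cluster of size at most $k$ has width at most $W(k)$.
\item For every $\phi$, every $\phi$-free cluster of height at most $k$ has width at most $W(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: empty columns.} Fix an integer $k\le k^*$, a rectangle of width $\lfloor W(k)\rfloor$ and height $H$, and sets $Y_1,\dots,Y_Q$, each consisting of at most $k+4Q$ of its rows. We look for columns
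\[
t_1<\dots<t_Q<t_Q'<\dots<t_1'
\]
of the rectangle, at mutual distance at least $3\nu$, with two properties:
\begin{enumerate}[(i)]
\item the rows $Y_i$ have no seed in the columns $[t_i,t_i+m)\cup(t_i'-m,t_i']$;
\item the rectangle contains no birth within the columns $[t_1,t_1']$.
\end{enumerate}
A given block of $m$ columns has no seed in the rows $Y_i$ with probability at least $cp^{k/h}$. A piece of the rectangle of width $Cp^{-k/h}$ contains a birth with probability $o(1)$, since $B=3\beta$. So each such piece contains suitable columns with probability at least $c$. There are $cp^{-1-\delta}$ disjoint pieces, and at most $L^2H2^{QH}$ choices for $k$, the rectangle and the sets $Y_i$. With high probability, suitable columns therefore exist for every choice. We assume this from now on.

\emph{Step 2: a local obstruction.} Let $\K$ be a cluster and $\R$ a union of classes of rows. (We also allow $\K$ to be a $\phi$-free cluster, with $\R$ the complement of $\B_\phi$.) Suppose that $z$ is the first output of $\K$ in $[t_i,t_i']\times\R$. If $z$ is produced by (H) or (V), its \emph{guide} is the row of $b$, which has the same class as the row of $z$. If $z$ is produced by (C), its guide is a row of its frame that lies in $\R$, if there is one. We claim that
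\begin{equation}\label{e:guide}
\text{$z$ has no guide in $Y_i$.}
\end{equation}
Suppose it does, and consider the bar of the frame in the guide row. Within the columns $[t_i,t_i']$ this bar can contain only seeds. By (i) it avoids $t_i$ and $t_i'$, and by (ii) it does not lie between them. So it is disjoint from $[t_i,t_i']$. This rules out (V) and (C), where the bar meets the column of $z$. For (H) it forces $z$ to be in column $t_i$ with $\epsilon=1$, or in column $t_i'$ with $\epsilon=-1$. But then the trigger is neither a seed, by (i), nor an earlier output. This proves \eqref{e:guide}.

\emph{Step 3: proof of \textup{(a)}.} Suppose that $\K$ has size at most $k$ and width greater than $W(k)$. Choose the rectangle within the columns spanned by $\K$, so that it contains all rows used by $\K$.

Divide the $Q=6w^2$ classes into $3w$ intervals of length $2w$. One of them, say $[q-w,q+w)$, contains the classes of at most $N/3w\le k$ anchor rows. For $1\le i\le Q-w+1$, let $\R_i$ consist of the rows with class in $[q,q+w+i-2]$. Let $Y_1$ be the set of rows of $\R_1$ that contain a bar of a frame used by $\K$. Each of these rows comes from a different anchor row with class in $[q-w,q+w)$, so $|Y_1|\le k$. For $i\ge2$, let $Y_i$ be the set of anchor rows of class $q+w+i-2$, so that again $|Y_i|\le k$.

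We show by induction that $\K$ has no output in $[t_i,t_i']\times\R_i$. Since $\R_1$ consists of $w$ consecutive classes, any output in $\R_1$ has a guide, and this guide lies in $Y_1$. So the case $i=1$ follows from \eqref{e:guide}.

Let $i\ge2$, and suppose that $z$ is the first output in $[t_i,t_i']\times\R_i$. By the induction hypothesis, its row has class $q+w+i-2$. Its frame has no bar in $\R_{i-1}$, because such a bar would be a birth. The $w$ classes just below that of $z$ all belong to $\R_{i-1}$. Hence $z$ is produced by (H) or (V) with $b=a$, and its guide lies in $Y_i$. This contradicts \eqref{e:guide}.

For $i=Q-w+1$ the set $\R_i$ contains all rows. So $\K$ avoids $3\nu$ consecutive columns inside its span, contradicting its connectedness.

\emph{Step 4: proof of \textup{(b)}.} Argue in the same way, with $\R$ the complement of $\B_\phi$, and with $Y_1$ the set of all rows within $2Q$ of the $\phi$-free cluster $\K$. Every output of $\K$ in $\R$ has a guide in $Y_1$. By \eqref{e:guide}, $\K$ has no output in $[t_1,t_1']\times\R$. An output of $\K$ in the columns $[t_2,t_2']$ would use a bar in $[t_1,t_1']\times\R$, and this bar would be a birth. So there is no such output, again contradicting connectedness.
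\end{proof}

\section{Upper bounds on vertical growth}\label{s:rows}

\subsection{Rows that must be paid for}

Let $\K$ be a cluster or a $\phi$-free cluster. A row is \emph{paid} for $\K$ if it contains a birth used by an output of $\K$, or a key that consists of seeds and is used by an output of $\K$. Let $Y(\K)$ be the set of paid rows, and put $\widehat Y(\K):=Y(\K)+[0,w)$.

\begin{lemma}\label{l:paid}
\begin{enumerate}[\upshape(a)]
\item If $\K$ is a cluster, then $[y,y+2w)\subset\widehat Y(\K)$ for every anchor row $y$ of $\K$.
\item If $\K$ is a $\phi$-free cluster of height $t\ge100Q$, then $\widehat Y(\K)$ has at least $t/10Q$ elements outside $\phi+[0,2w)+Q\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call a row $y$ \emph{covered} if $[y,y+w)\subset\widehat Y(\K)$. Paid rows are covered. If $y$ and $y+w$ are covered, then so are all rows between them.

We show by induction on time that every row containing an output of $\K$, or a bar of a frame used by $\K$, is covered. Such a bar is a birth or contains an earlier output, so its row is covered. Now consider the first output of $\K$ in a given row. If it is produced by (H) or (V), then the sites it uses in that row are seeds, so the row is paid. If it is produced by (C), then it lies between the two bars of its frame, so the row is covered. This completes the induction, and (a) follows.

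(b) Repeat the induction with $Y(\K)\cup\B_\phi$ in place of $Y(\K)$. The rows of $\B_\phi$ are then covered from the start, and the argument applies unchanged to all other rows. For every anchor row $y$ we obtain
\[
[y,y+2w)\subset\widehat Y(\K)\cup\big(\phi+[0,2w)+Q\ZZ\big).
\]
Since $y$ is not of class $\phi$, the left side is not contained in $\phi+[0,2w)+Q\ZZ$. So every output of $\K$ is within $2Q$ rows of an element of $\widehat Y(\K)$ outside that set. The rows of $\K$ have gaps of at most $2Q$, and (b) follows.
\end{proof}

\subsection{Where permits can occur}

A site $a$ is \emph{licensed} if $A$ displays $\lozenge$ at $a-(0,nQ)$ for some $n\in S\cap[1,H]$. It is \emph{suspect} if the set
\[
a+\big([-2H,2H]\times([-2H,0]\cap Q\ZZ)\big)
\]
contains two sites at which $A$ displays $\lozenge$, or one site at which $A$ displays another symbol. Both properties depend only on seeds less than $w$ rows above $a$ or lower.

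\begin{lemma}\label{l:permit}
Let $\K$ be a cluster of height at most $H$, and let $z\in\K$ be produced by \textup{(V)} with anchor $a$. Suppose that all outputs of $\K$ within $3H$ columns of $a$ have the same phase as $z$. Then $a$ is licensed or suspect.
\end{lemma}

\begin{proof}
We trace the permit at $a$ backwards. Consider a symbol $\sigma$ displayed at a site $a'\in a+(\ZZ\times Q\ZZ)$ and used by an output of $\K$, with $a'$ within $2H$ columns of $a$. If $A$ displays $\sigma$ at $a'$, we stop. Otherwise some site of $a'+(\{0\}\times D_\sigma)$ is an output of $\K$, with the same phase as $z$. Because the sets $D_\sigma$ are disjoint subsets of $\{1,\dots,w-1\}$, this output was produced by (C), with anchor $a'$ and an instruction with result $\sigma$. We continue with the inputs of that instruction.

Each step goes down $Q$ rows, so there are at most $H/Q+2$ consecutive steps. Each step moves at most one column, except for a final step to a launch. So the whole derivation stays inside the set in the definition of a suspect site.

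If $a$ is not suspect, then every branch of the derivation ends at one and the same launch, at a site $a_0$. All other symbols in the derivation are then of the form $\omega_n(i)$, displayed at $a_0+(i,nQ)$. In particular the permit is $\oplus$, and $a=a_0+(0,nQ)$ with $n\in S\cap[1,H]$.
\end{proof}

\begin{lemma}\label{l:few}
With high probability the following hold.
\begin{enumerate}[\upshape(a)]
\item Every horizontal interval of length $X\le p^{-\beta-6}$ contains at most $p^{-C\delta}(p^{-2}+Xp^d)$ sites that are licensed or suspect.
\item Every rectangle of width $p^{-\beta-6}$ and height $H$ contains at most $p^{-1-\delta}$ disjoint births.
\end{enumerate}
\end{lemma}

\begin{proof}
The sites of the interval are licensed independently, each with probability at most $p^{d-O(\delta)}$, by \eqref{e:S}. Next, cut the interval into blocks of length $H$. A block contains a suspect site with probability at most $CH^2p^{10}+CH^4p^{10}\le p^5$, and these events have a bounded range of dependence. By the binomial tail bound, there are at most $C(p^{-1-\delta}+Xp^5/H)$ such blocks and at most $p^{-2}+Xp^{d-O(\delta)}$ licensed sites, except with probability $\exp(-cp^{-1-\delta})$. Since $d<5$, this gives (a).

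The rectangle in (b) has area at most $p^{-\beta-8}$. So it contains $r$ disjoint births with probability at most $p^{(B-\beta-8)r}$. Both parts now follow from a union bound.
\end{proof}

\section{No cheaper droplets: proof of Theorem \ref{t:key}(b)}\label{s:upper}

Assume that the conclusions of Lemmas~\ref{l:width} and~\ref{l:few} hold. Assume also that there is no birth in $[0,p^{-\beta-6}]\times\{0\}$, which is true with high probability. Suppose that $A$ percolates. We extract an unlikely arrangement of seeds.

\subsection{Clusters at all scales}

The outputs in $[0,p^{-\beta-6}]\times\{0\}$ eventually belong to a single cluster, which is wider than $W(k^*)$. So some cluster has size at least $k^*$. Let $\K$ be the first such cluster. It is formed from a bounded number of clusters of size less than $k^*$. Hence $\K$, together with all the sites it uses, lies in a rectangle $R$ of width $\lfloor p^{-\beta-6}\rfloor$ and height $H$.

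For $1\le i\le(\beta+4)/\delta$, let $\K_i$ be the first cluster contained in $\K$ with size at least $i\delta h$. By the same reasoning, its width is at most $CW(i\delta h)$.

We next measure the interference between phases. Let $t_\phi$ be the largest height of a $\phi$-free cluster contained in $\K$, or $0$ if there is none. Let $\phi^*$ minimise $t_\phi$, and let $u$ be the largest multiple of $\delta$ with
\[
u\le\beta/2\qquad\text{and}\qquad uh\le t_{\phi^*}.
\]
Note that $\beta/2$ is itself a multiple of $\delta$. If $u>0$, then for every $\phi$ let $\K^\phi$ be the first $\phi$-free cluster contained in $\K$ with height at least $uh$. Its width is at most $CW(uh)$, by Lemma~\ref{l:width}(b).

Let $\mathcal F_i$ consist of $\K_i$ and, if $i\delta\ge u>0$, of all the $\K^\phi$. Let $U_i$ be the set of columns within distance $\nu$ of a member of $\mathcal F_i$. Then $U_i$ is a union of at most $Q+1$ intervals, and
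\begin{equation}\label{e:U}
|U_i|\le p^{-1-i\delta-2\delta}.
\end{equation}

\subsection{Interference costs rows}

Put $\eta:=1/(10Qw)$. We claim that the number of rows paid for some member of $\mathcal F_i$ is at least
\begin{equation}\label{e:count}
\big(2i\delta+\eta u\mathbf 1_{\{i\delta\ge u\}}\big)h.
\end{equation}
Each paid row contributes at most $w$ elements to the sets $\widehat Y$, so we can use Lemma~\ref{l:paid}. There are two cases.

If $\kappa(\K_i)=N/3w$, then $\widehat Y(\K_i)$ contains all $N$ anchor rows. So there are at least $N/w\ge3i\delta h$ paid rows, which is enough.

Otherwise $\kappa(\K_i)=N_\phi$ for some $\phi$. Then $\widehat Y(\K_i)$ has at least $2wi\delta h$ elements inside $\phi+[0,2w)+Q\ZZ$. If $i\delta\ge u>0$, then $\widehat Y(\K^\phi)$ has at least $uh/10Q$ elements outside this set. Dividing by $w$ proves \eqref{e:count}.

By \eqref{e:count} we can choose successively \emph{disjoint} sets of rows $Y_1,Y_2,\dots$, where each row of $Y_i$ is paid for a member of $\mathcal F_i$, and
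\[
|Y_i|=\lfloor2\delta h\rfloor+\lfloor\eta uh\rfloor\mathbf 1_{\{i\delta=u\}}.
\]

\subsection{Interference buys few permits}

Let $\Z$ be a maximal collection of disjoint births in $R$. Every birth in $R$ meets a member of $\Z$, and $|\Z|\le p^{-1-\delta}$ by Lemma~\ref{l:few}(b).

For $y\in Y_i$ we define a set of columns $P_y\subset U_i$. If $u=\beta/2$, let $P_y=U_i$. If $u<\beta/2$, let $P_y$ consist of those $x\in U_i$ for which
\begin{itemize}
\item one of the sites $(x,y-Q)$ and $(x,y-Q-w)$ is licensed or suspect, or
\item column $x$ is within distance $p^{-1-u-3\delta}$ of a member of $\Z$.
\end{itemize}

Suppose that the row $y\in Y_i$ contains no member of $\Z$. We claim that
\begin{equation}\label{e:key}
[x,x+\beta)\times\{y\}\subset A\qquad\text{for some }x\in P_y.
\end{equation}
Since $y$ is paid and contains no birth in $R$, it contains a key of seeds. This key starts in a column $x\in U_i$ and is used by an output of $\K$ with anchor $(x,y-Q)$ or $(x,y-Q-w)$. If $u=\beta/2$, we are done.

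So let $u<\beta/2$. Then every $\phi^*$-free cluster in $\K$ has height less than $(u+\delta)h$. It therefore has width at most $p^{-1-u-2\delta}$, and it uses a birth. If $\K$ has an output of phase other than $\phi^*$ within $3H$ columns of $x$, it follows that $x$ is within $p^{-1-u-3\delta}$ of a member of $\Z$. If not, then the anchor is licensed or suspect, by Lemma~\ref{l:permit}. This proves \eqref{e:key}.

Let $G_u:=g_u$ for $u<\beta/2$, and $G_{\beta/2}(x):=x$. By \eqref{e:U} and Lemma~\ref{l:few},
\begin{equation}\label{e:P}
|P_y|\le p^{-G_u(1+i\delta)-C\delta}\qquad\text{for }y\in Y_i.
\end{equation}

\subsection{The union bound}

Fix possible values of $R$, $u$, $(U_i)$, $(Y_i)$ and $\Z$. We bound the probability of the following event: all members of $\Z$ consist of seeds, and both \eqref{e:key} and \eqref{e:P} hold for every row $y\in\bigcup_iY_i$ that contains no member of $\Z$.

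Reveal the seeds row by row, from the bottom up. With the above data fixed, $P_y$ is determined by the rows below $y$. So a row $y\in Y_i$ with no member of $\Z$ satisfies \eqref{e:key} and \eqref{e:P} with conditional probability at most
\[
p^{(\beta-G_u(1+i\delta))_+-C\delta}.
\]
The rows containing members of $\Z$ contribute $p^{B|\Z|}$ in total. There are at most $|\Z|$ of them, so inserting the displayed factor for these rows too costs at most $p^{-\beta|\Z|}$. The event therefore has probability at most
\[
p^{2\beta|\Z|}\,p^{(\Phi(u)-O(\delta))h},\qquad\text{where}\quad
\Phi(u):=2\int_1^{\beta+5}\big(\beta-G_u(x)\big)_+\,dx+\eta u(\beta-1-u).
\]

Since $|R|\le p^{-\beta-8}$, the sum of $p^{2\beta|\Z|}$ over all $\Z$ is at most $2$. By periodicity there are $L^2$ choices for $R$. There are $p^{-O(1/\delta)}$ choices for $u$ and $(U_i)$, and $(C/\delta)^H$ choices for $(Y_i)$. Both of these numbers are at most $p^{-\delta h}$ for small $p$. Hence
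\begin{equation}\label{e:final}
\mathbb P(A\text{ percolates})\le o(1)+L^2\max_u\,p^{(\Phi(u)-O(\delta))h}.
\end{equation}

It remains to minimise $\Phi$. By \eqref{e:integral}, $\Phi(0)=2m\lambda(s)$. Since $\beta\ge500Qw$, we have $\eta(\beta-1-u)\ge24$ for all $u\le\beta/2$. Recall that $d<5$. For $u<\beta/2$, equation \eqref{e:integral} gives
\[
\Phi(u)-\Phi(0)=u\big(\eta(\beta-1-u)-2d\big)\ge0.
\]
For $u=\beta/2$ we get
\[
\Phi(u)-\Phi(0)\ge12\beta-2d(\beta-2)\ge0.
\]
So the last term of \eqref{e:final} is at most $L^2\exp\big(-(2\lambda(s)-O(\delta))\frac1p\log^2\frac1p\big)$. This tends to $0$ if the constant $C$ in Theorem~\ref{t:key} is large. \qed

\section{The critical probability: proofs of Theorem \ref{t:main} and Corollary \ref{c:main}}\label{s:pc}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\lambda^*>0$, and choose $\beta\ge\beta_0$ with $(\beta-2)/6>\lambda^*$. As $s$ ranges over $(\frac13,\frac12)$, the bracket in \eqref{e:lambda} ranges over an open interval of positive numbers, of length $(\beta-2)/6$. This interval contains $m\lambda^*$ for some integer $m\ge1$. For this $m$, let
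\[
I:=\{\lambda(s):\tfrac13<s<\tfrac12\}.
\]
The function $\lambda(s)$ is affine with rational coefficients. So an admissible sequence in $I$ can be written as $\lambda_j=\lambda(s_j)$ with $(s_j)$ admissible. Let $\U$ be the family given by Theorem~\ref{t:key}.

For a constant $C'$, consider
\[
p=\Big(\lambda_J\pm\frac{C'}J\Big)\frac{(\log\log L)^2}{\log L}.
\]
Then $\log\frac1p=(1+o(1/J))\log\log L$ and $|j(1/p)-J|\le1$. Consequently $\delta=(1+o(1))/2J$ and $\lambda(s)=\lambda_J+O(1/J)$, with an implied constant that does not depend on $C'$. Moreover,
\[
\log L=\Big(\lambda_J\pm\frac{C'+o(1)}J\Big)\frac1p\log^2\frac1p.
\]
If $C'$ is large, then Theorem~\ref{t:key}(a) applies for the plus sign and Theorem~\ref{t:key}(b) for the minus sign. So $p_c(\ZZ_L^2,\U)$ lies between the two values of $p$ for all large $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Any computable sequence of rationals $(\mu_n)$ in $I$ can be slowed down to an admissible one, as follows. Start with $\lambda_1=\mu_1$ and with target $\mu_1$. Obtain $\lambda_{j+1}$ by moving from $\lambda_j$ towards the current target $\mu_n$ by $1/j$, or by less if the target is reached. If $\lambda_{j+1}=\mu_n$ and $\mu_{n+1}$ can be computed in $j$ steps, change the target to $\mu_{n+1}$.

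Since $\sum1/j=\infty$, every $\mu_n$ is reached, at some index $j\ge n$. The two sequences have the same upper and lower limits. By Theorem~\ref{t:main}, these are also the upper and lower limits of $\Lambda_\U(L)$, for a family $\U$ that can be computed from a program for $(\mu_n)$.

(a) Let $\lambda>0$ be limit computable, and take $I\ni\lambda$. Apply the above to a computable sequence in $I$ that converges to $\lambda$. Conversely, a sharp constant is positive by \cite{BDMS}. It is limit computable because $p_c(\ZZ_L^2,\U)$ is the unique solution in $(0,1)$ of a polynomial equation that can be computed from $L$.

(b) Fix two distinct rationals in an interval $I$. Given a Turing machine, let $\mu_n$ alternate between them as long as the machine has not halted within $n$ steps, and stay constant afterwards. The resulting family has a sharp constant if and only if the machine halts.

(c) Take $I\ni\frac1{12}$. Let $k_1,k_2,\dots$ be a computable enumeration, without repetition, of the halting set. Put $\mu_n=\frac1{12}+\varepsilon2^{-k_n}$, where $\varepsilon>0$ is a small rational. The resulting family has sharp constant $1/12$.

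Suppose that $\Lambda_\U(L)$ converged at a computable rate. By Theorem~\ref{t:main} so would $\lambda_j$, and hence so would $\mu_n$. Given $k$, we could then compute an $n_0$ such that $k_n>k$ for all $n>n_0$. Inspecting $k_1,\dots,k_{n_0}$ would decide whether $k$ lies in the halting set, which is impossible.
\end{proof}

\end{document}
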